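\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,fullpage,enumerate}
\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{subsection}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bA{\mathbb{A}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\tG{\widetilde{G}}
\def\tK{\widetilde{K}}
\def\tW{\widetilde{W}}
\def\half{\tfrac12}
\def\eps{\varepsilon}
\def\pf{\noindent\underline{Proof}: }
\def\qed{$\blacksquare$\medskip}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}

\title{Archimedean descent and Whittaker coefficients of cusp forms on the metaplectic group}
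\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Lapid and Mao on Whittaker coefficients of cusp forms on the metaplectic group $\Mp_{2n}$, for every $n$ and over every number field. In general rank it was known over totally real fields, for forms in the discrete series at infinity. What was missing is a local identity at the Archimedean places. We establish it for all generic unitary representations of $\GL_{2n}(\R)$ and $\GL_{2n}(\C)$ with symplectic parameter, and we show at the same time that their local descent is irreducible. As in Beuzart-Plessis's work on Asai integrals, the identity is checked on a dense set of tempered representations and then carried along holomorphic families of Whittaker functions.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to finish the proof of the conjecture of Lapid and Mao \cite[Conjecture 1.3]{LM1} on Whittaker coefficients of metaplectic cusp forms, by supplying the local theory at the real and complex places.

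Waldspurger \cite{Wa} discovered that squares of Fourier coefficients of modular forms of half-integral weight are central values of $L$-functions. Exact forms of his theorem over number fields are due to Baruch--Mao \cite{BM} and Qiu \cite{Qiu}. The conjecture of Lapid and Mao extends them to arbitrary rank, in the style of the Ichino--Ikeda conjecture.

To state it, let $\bF$ be a number field with ad\`eles $\bA$, and let $\psi$ be a nontrivial character of $\bF\backslash\bA$. Let $N$ be the upper unipotent subgroup of $\Sp_{2n}$ and $\psi_N$ the generic character of Section \ref{groups}. Let $\pi=\pi_1\boxplus\dots\boxplus\pi_r$ be an isobaric representation of $\GL_{2n}(\bA)$. We assume that the $\pi_i$ are cuspidal and pairwise distinct, that $L^S(s,\pi_i,\wedge^2)$ has a pole at $s=1$, and that $L^S(\half,\pi_i)\neq0$. The descent of Ginzburg, Rallis and Soudry \cite{GRS2} attaches to $\pi$ an irreducible genuine $\psi_N$-generic cuspidal representation $\widetilde\pi$ of $\Mp_{2n}(\bA)$. Set
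$$\cW^{\psi}(\varphi)=\int_{N(\bF)\backslash N(\bA)}\varphi(u)\psi_N(u)^{-1}du .$$
At each place $v$, let $I_v(\varphi_v,\varphi_v^\vee)$ be the regularization of $\int_{N(\bF_v)}\langle\widetilde\pi_v(u)\varphi_v,\varphi_v^\vee\rangle\psi_N(u)^{-1}du$ defined in \cite[\S2]{LM1}. We use Tamagawa measures. The local pairings multiply to the Petersson pairing.

\begin{theointro}\label{thm global}
For all factorizable $\varphi\in\widetilde\pi$, $\varphi^\vee\in\widetilde\pi^\vee$ and every sufficiently large finite set $S$ of places,
$$\cW^{\psi}(\varphi)\,\cW^{\psi^{-1}}(\varphi^\vee)=2^{-r}\prod_{i=1}^n\zeta_\bF^S(2i)\;\frac{L^S(\half,\pi)}{L^S(1,\pi,\Sym^2)}\prod_{v\in S}I_v(\varphi_v,\varphi_v^\vee).$$
\end{theointro}

Lapid and Mao \cite{LM2} proved this formula up to a product of local constants $c_{\pi_v}$, and conjectured that $c_{\pi_v}=\epsilon(\half,\pi_v,\psi_v)$. They proved that identity at the finite places in \cite{LM3}. Ichino, Lapid and Mao \cite[Appendix B]{ILM} proved it at a real place when $\widetilde\pi_v$ is square-integrable. Theorem \ref{thm global} was therefore known for $\bF$ totally real and $\widetilde\pi_\infty$ in the discrete series; this is the state of the problem recorded recently in \cite{MW}. That hypothesis excludes Maass forms and every field with a complex place. It also appears in the work of Furusawa and Morimoto \cite{FM} on B\"ocherer's conjecture, which uses the formula. The analogous conjecture is known for unitary groups \cite{BPC,Mo}. Lapid, Mao and Morimoto \cite{LMM} have just treated symplectic and even orthogonal groups, assuming temperedness at the Archimedean places; the Plancherel measure is among their tools too.

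We now describe the local result. Let $F=\R$ or $\C$ and let $\pi$ be an irreducible generic representation of $\GL_{2n}(F)$. Let $W$ be a section of the representation of $\Sp_{4n}(F)$ induced from $\pi$, and let $\Phi\in\mathcal S(F^n)$. A Fourier--Jacobi integral produces from them a Whittaker function $\cA_s(W,\Phi)$ on $\Mp_{2n}(F)$. Integrating it against a second Whittaker function $\tW$ gives a Zeta integral $Z(s,\tW,W,\Phi)$. The \emph{local descent} $\mathcal D_\psi(\pi)$ is the space generated by the functions $\cA_{-1/2}(M(\half)W,\Phi)$, where $M(s)$ is the standard intertwining operator. Section \ref{notation} contains the definitions.

\begin{theointro}\label{thm local}
Assume that the Langlands parameter of $\pi$ is symplectic and that its exponents lie in $]-\half,\half[$. (The second condition holds if $\pi$ is unitary.) Let $\sigma$ be the $\psi_N^{-1}$-generic genuine representation of $\Mp_{2n}(F)$ with the same parameter. Then:
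\begin{enumerate}[(i)]
\item $\mathcal D_{\psi^{-1}}(\pi)$ and $\mathcal D_\psi(\pi)$ are the Whittaker models of $\sigma$ and $\sigma^\vee$. In particular they are irreducible.
\item The Zeta integrals converge at $s=\half$, and there is a nonzero invariant pairing $[\cdot,\cdot]$ between these two spaces such that $Z(\half,\tW,W,\Phi)=[\tW,\cA_{-1/2}(M(\half)W,\Phi)]$.
\item We have $c_\pi=\epsilon(\half,\pi,\psi)$. That is, the regularized integral satisfies
$$\int_N[\sigma(u)\tW,\tW^\vee]\,\psi_N(u)\,du=\epsilon(\half,\pi,\psi)\,\tW(1)\,\tW^\vee(1).$$
\end{enumerate}
\end{theointro}

For local components of automorphic representations, irreducibility and (ii) were obtained by global means in \cite{LM2}. The essential new point is (iii).

Our strategy comes from Beuzart-Plessis \cite{BP1}. He observed that an identity between local Zeta integrals needs to be checked only on a dense set of tempered representations. Bounds for Whittaker functions that are uniform in holomorphic families then extend it to all tempered representations, and from there to non-tempered ones. We carry these bounds over to the metaplectic group and argue in the same way.

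In \cite{BP1} the identity on the dense set is extracted from a global one. Here the global identity is what we want to prove, so another source is needed. We take the tempered $\pi$ with multiplicity-free parameter and expand $\cA_{-s}(M(s)W,\Phi)$ by the Plancherel formula. The local functional equation inserts a $\gamma$-factor into the spectral integral. As $s\to\half$, this factor becomes a Poisson kernel concentrated at $\sigma$, and the Plancherel density is exactly what normalizes its mass. Passing to the limit in a spectral integral of $\gamma$-factors is an idea of \cite{BP2}. The link between (iii) and formal degrees, for square-integrable $\sigma$, is that of \cite{ILM}.

Like the conjecture, Theorem \ref{thm global} concerns the image of the descent. It says nothing about the generic cusp forms that come from $\SO_{2n-1}$ by theta lifting. Its proof uses \cite{LM2} and, at the finite places, \cite{LM3}.

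The paper is organized as follows. Part \ref{prelim} is harmonic analysis on $\Mp_{2n}(F)$. Sections \ref{groups} and \ref{families} fix notation, Section \ref{bounds} gives the uniform bounds, and Sections \ref{planch} and \ref{density} treat the Plancherel formula. The Zeta integrals are the subject of Part \ref{zeta}. They are defined in Section \ref{notation} and estimated in Section \ref{conv}. Section \ref{statement} recalls their functional equation and reduces Theorem \ref{thm local} to a single identity. That identity is proved for a dense set in Section \ref{dense} and in general in Section \ref{general}. Theorem \ref{thm global} is deduced in Section \ref{global}.

\subsection{General notation}

Except in Section \ref{global}, $F$ is $\R$ or $\C$, $|\cdot|$ is its normalized absolute value, and $\psi$ is a nontrivial unitary character of $F$. We write $f_1\ll f_2$ if $f_1\leqslant Cf_2$ for some constant $C$. Representations are smooth admissible Fr\'echet representations of moderate growth. All local factors are Artin factors, and $\gamma(s,\rho)=\epsilon(s,\rho,\psi)L(1-s,\rho^\vee)/L(s,\rho)$.

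\section{Preliminaries}\label{prelim}

\subsection{Groups}\label{groups}

We follow the conventions of \cite[\S3]{ILM}. Let $w_n$ be the antidiagonal matrix with entries $1$, and let $G=\Sp_{2n}(F)$ be defined by the form $\left(\begin{smallmatrix}&w_n\\-w_n&\end{smallmatrix}\right)$. Let $\tG$ be its metaplectic double cover, which is split if $F=\C$, and $\tK$ the preimage of the standard maximal compact subgroup $K$. The upper unipotent subgroup $N$ and the group $A$ of matrices $a=\diag(a_1,\dots,a_n,a_n^{-1},\dots,a_1^{-1})$, $a_i>0$, lift uniquely to $\tG$, and $\tG=NA\tK$. We put
$$\ell(u)=u_{1,2}+\dots+u_{n-1,n}-\half u_{n,n+1},\qquad\psi_N=\psi\circ\ell .$$
Haar measures are given by the gauge forms attached to integral matrices and by the self-dual measure of $F$. A product of two genuine functions is a function on $G$, and is integrated over $G$.

Let $\delta_B$ be the modular character of the Borel subgroup, $\det a=a_1\cdots a_n$ and $\|a\|=\prod_i\max(|a_i|,|a_i|^{-1})$. We extend $\|\cdot\|$ to a $\tK$-biinvariant function on $\tG$. Harish-Chandra's function $\Xi$ of $G$ satisfies, for every $\theta>0$,
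\begin{equation}\label{xi}
\Xi(a)\ll\delta_B(a)^{1/2}\|a\|^\theta,\qquad\int_K\Xi(gkg')dk=\Xi(g)\Xi(g').
\end{equation}

\subsection{Families of representations}\label{families}

We use the same letter for a representation of a general linear group and for its parameter. An irreducible bounded representation of the Weil group $W_F$ is either a character or, if $F=\R$, of the form $D_l|\cdot|^{it}$ with $l\geqslant1$ and $t\in\R$. Here $D_l$ is induced from $z\mapsto(z/\overline z)^{l/2}$. The symplectic ones are the $D_l$ with $l$ odd.

Let $\delta_1,\dots,\delta_b$ be irreducible and bounded, of dimensions $n_1,\dots,n_b$. Let $\phi_0=D_{l_1}\oplus\dots\oplus D_{l_m}$ with $l_1>\dots>l_m$ odd, and suppose that $n_1+\dots+n_b+m=n$. (If $F=\C$ then $m=0$.) For $\lambda\in\C^b$ set
$$\phi_\lambda=\phi_0\oplus\bigoplus_{i=1}^b\left(\delta_i|\cdot|^{\lambda_i}\oplus\delta_i^\vee|\cdot|^{-\lambda_i}\right).$$
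Let $\pi_\lambda$ be the representation of $\GL_{2n}(F)$ induced from the irreducible summands of $\phi_\lambda$. Its central character is trivial. For $\lambda$ in
$$\cU=\{\lambda\in\C^b\mid|\Re(\lambda_i)|<\half\text{ for all }i\}$$
it is irreducible and generic. Every $\pi$ as in Theorem \ref{thm local} is one of these.

There is exactly one genuine $\psi_N^{-1}$-generic discrete series $\delta_0$ of $\Mp_{2m}(F)$ with infinitesimal character $(l_1/2,\dots,l_m/2)$ \cite{AB,Vo}. Let $Q=LU_Q$ be the standard parabolic subgroup with $L=\prod_i\GL_{n_i}\times\Sp_{2m}$, and let $\overline Q$ be its opposite. Let $\chi_\psi$ be the genuine character of the cover of $\GL_1$ given by the Weil index, normalized as in \cite{Ka}. Put
$$\delta=\delta_1\chi_\psi\boxtimes\dots\boxtimes\delta_b\chi_\psi\boxtimes\delta_0 .$$
Let $\sigma_\lambda$ be the representation of $\tG$ induced from $\overline Q$ and the twist $\delta_\lambda$ of $\delta$ by $\prod_i|\det|^{\lambda_i}$. Its parameter is $\phi_\lambda$. We call $(\sigma_\lambda)$ a \emph{family}, and realize its members on one space by restriction to $\tK$. The pairing with $\sigma_\lambda^\vee$ is $\int_{U_Q}\langle e(u),e^\vee(u)\rangle du$. For $\lambda\in\cU$, the representation $\sigma_\lambda$ is a direct sum of irreducible ones, by \cite[\S5]{GI1} and \cite{GI2}.

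Choose Whittaker functionals $J_\delta$ on $\delta$ and $J_\delta^\vee$ on $\delta^\vee$ such that
$$J_\delta(v)J_\delta^\vee(v^\vee)=\int_{N\cap L}\langle\delta(u)v,v^\vee\rangle\psi_N(u)du .$$
This integral converges absolutely. The Jacquet integrals
$$J_\lambda(e)=\int_{U_Q}J_\delta(e(u))\psi_N(u)du,\qquad J_\lambda^\vee(e^\vee)=\int_{U_Q}J_\delta^\vee(e^\vee(u))\psi_N(u)^{-1}du$$
extend to entire functions of $\lambda$, and span the spaces of Whittaker functionals \cite[Chapter 15]{W}. So for $\lambda\in\cU$ exactly one summand of $\sigma_\lambda$ is $\psi_N^{-1}$-generic. It is the representation $\sigma$ of Theorem \ref{thm local} for $\pi=\pi_\lambda$. On it, the Archimedean regularization of \cite[\S2]{LM1} is by definition
\begin{equation}\label{reg}
\int_N\langle\sigma(u)e,e^\vee\rangle\psi_N(u)du=J_\lambda(e)J_\lambda^\vee(e^\vee).
\end{equation}

We write $\tW_e(g)=J_\lambda(\sigma_\lambda(g)e)$ and $\tW^\vee_{e^\vee}(g)=J^\vee_\lambda(\sigma^\vee_\lambda(g)e^\vee)$. For $h\in C_c^\infty(\tG)$ genuine, there is a unique $e_{h,\lambda}\in\sigma_\lambda$ with
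\begin{equation}\label{eh}
\langle e_{h,\lambda},e^\vee\rangle=\int_Gh(g)\tW^\vee_{e^\vee}(g)dg,\qquad e^\vee\in\sigma_\lambda^\vee .
\end{equation}
It depends holomorphically on $\lambda$. We denote its Whittaker function by $\tW_{h,\sigma_\lambda}$.

\subsection{Uniform bounds for families of Whittaker functions}\label{bounds}

The arguments of this section are those of \cite[\S\S2.4--2.6]{BP1}. We go through them because that reference deals with linear groups.

For $\theta>0$, let $\cC_\theta$ be the Fr\'echet space of smooth genuine functions $\tW$ with $\tW(ug)=\psi_N(u)^{-1}\tW(g)$ such that, for every $R>0$ and every left-invariant differential operator $X$,
$$|X\tW(ak)|\ll\delta_B(a)^{1/2}\|a\|^\theta\prod_i(1+|a_i|)^{-R},\qquad a\in A,\ k\in\tK .$$
For $\varphi$ continuous and compactly supported on $\tG$, put $\tW^\varphi(g)=\int_{\tG}\varphi(x)\tW(xg)dx$.

\begin{lem}\label{smoothing}
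Let $\mathcal X$ be a set of smooth genuine functions with $\tW(ug)=\psi_N(u)^{-1}\tW(g)$. Suppose that there are $p$ and $\theta'<\theta$ such that, for each $\varphi\in C_c^p(\tG)$ and each $X$,
$$|(X\tW)^\varphi(g)|\ll\Xi(g)\|g\|^{\theta'},\qquad\tW\in\mathcal X,\ g\in\tG .$$
Then $\mathcal X$ is a bounded subset of $\cC_\theta$.
\end{lem}

\pf Let $\overline B$ be the identity component of the preimage of the lower Borel subgroup, and $\Delta$ a left-invariant Laplacian on it. For $q$ large, elliptic regularity \cite[Lemma 3.7]{BK} gives $\varphi_1,\varphi_2\in C_c^p(\overline B)$ such that $f(1)=\int(\varphi_1\Delta^qf+\varphi_2f)$ for every smooth $f$. Take $\varphi_N\in C_c^\infty(N)$ with $\int\varphi_N\psi_N^{-1}=1$. As $N\overline B$ is open, $\varphi_N\otimes\varphi_i$ defines a function $\varphi_i'\in C_c^p(\tG)$. Taking $f(x)=\tW(xg)$ we get
$$\tW(g)=\big((\Ad(g^{-1})\Delta^q)\tW\big)^{\varphi_1'}(g)+\tW^{\varphi_2'}(g).$$
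For $g=ak$, the coordinates of $\Ad(g^{-1})\Delta^q$ are $\ll\prod_\alpha(1+\alpha(a))^{R_0}$, the product being over the simple roots. Apply the identity to $X\tW$ and use \eqref{xi}. We obtain
$$|X\tW(ak)|\ll\delta_B(a)^{1/2}\|a\|^\theta\prod_\alpha(1+\alpha(a))^{R_0},$$
with $R_0$ independent of $X$.

Now choose a root vector $X_\alpha$ on which the differential of $\psi_N$ is nonzero. Then $\alpha(a)\tW(ak)$ is a constant multiple of $((\Ad(k^{-1})X_\alpha)\tW)(ak)$. Iterating, we may replace $R_0$ by any negative number. Finally, each $1+|a_i|$ is bounded by a power of $\prod_\alpha(1+\alpha(a))$. \qed

\begin{prop}\label{family bound}
Let $\lambda$ run over a compact set on which $|\Re(\lambda_i)|<\theta$ for all $i$, and let $e$ run over a bounded set. Then the functions $\tW_e$ form a bounded subset of $\cC_\theta$.
\end{prop}

\pf Choose $\theta'<\theta$ bounding the $|\Re(\lambda_i)|$. Write $\langle\sigma_\lambda(g)e,e^\vee\rangle$ as an integral over $K$ of matrix coefficients of $\delta_\lambda$. Those of $\delta$ are bounded by the $\Xi$-function of $L$ \cite{CHH}. The twisting character is at most $\|g\|^{\theta'}$, by Kostant's convexity theorem. Summing over $\tK$-types, we find a $\tK$-Sobolev norm $\nu$ such that
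$$|\langle\sigma_\lambda(g)e,e^\vee\rangle|\leqslant\Xi(g)\|g\|^{\theta'}\nu(e)\nu(e^\vee).$$
By the Banach--Steinhaus theorem, the $J_\lambda$ are bounded in one Sobolev space of negative order. Hence $\nu(J_\lambda\circ\sigma_\lambda(\varphi))$ is bounded in $\lambda$ if $\varphi\in C_c^p(\tG)$ and $p$ is large. Since $(X\tW_e)^\varphi(g)=\langle\sigma_\lambda(g)\sigma_\lambda(X)e,J_\lambda\circ\sigma_\lambda(\varphi)\rangle$, Lemma \ref{smoothing} applies. \qed

\subsection{The Plancherel formula for Whittaker functions}\label{planch}

Let $\mu$ be the Plancherel measure of $\tG$ on its genuine dual \cite{HC}. It is carried by the representations $\sigma$ unitarily induced from discrete series. For $h\in C_c^\infty(\tG)$ genuine,
\begin{equation}\label{HC}
h(g)=\int h_\sigma(g)d\m u(\sigma),\qquad h_\sigma(g)=\Tr\Big(\sigma(g)\int_Gh(x^{-1})\sigma(x)dx\Big).
\end{equation}
Let $\mathbf N(\sigma)$ be one plus the norm of the infinitesimal character of $\sigma$. The measure $\mu$ has polynomial growth in $\mathbf N$. The next statement is proved for linear groups in \cite[\S2.14]{BP2}; see also \cite[\S6.3]{SV}.

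\begin{prop}\label{whittaker planch}
For all $\theta,R>0$, the functions $\mathbf N(\sigma)^R\,\tW_{h,\sigma}$ form a bounded subset of $\cC_\theta$ as $\sigma$ runs over the members $\sigma_{it}$, $t\in\R^b$, of all the families. Moreover, integrating over these members,
$$\int_Nh(ug)\psi_N(u)du=\int\tW_{h,\sigma}(g)d\mu(\sigma).$$
\end{prop}

\pf Let $\cC^w_d$ be the space of smooth genuine functions all of whose two-sided derivatives are $\ll\Xi(g)(1+\log\|g\|)^d$. We first regularize the integral over $N$ on this space.

Conjugation by $\exp(z\rho^\vee)$, $z\in F$, multiplies $\ell$ by $e^z$; here $\rho^\vee$ is half the sum of the positive coroots. So there is a polynomial $\mathcal L$ of degree two in the vector fields of this action with $\mathcal L\psi_N=(1+\ell\overline\ell)\psi_N$. Put
$$\int^*_Nf\psi_N=\int_N\mathcal L^t\left[(1+\ell\overline\ell)^{-1}f\right]\psi_N .$$
By \cite[Lemma B.3.1]{BP3}, applied to the linear group $G$, the function $\Xi(u)(1+\log\|u\|)^d(1+\ell\overline\ell)^{-1}$ is integrable on $N$. Hence $\int^*$ is continuous on each $\cC^w_d$. It is the ordinary integral if $f$ has compact support. Any $f\in\cC^w_d$ is the limit in $\cC^w_{d+1}$ of its products with smooth cut-off functions having uniformly bounded derivatives. It follows that $\int^*$ has the expected equivariance under left and right translation by $N$. It also follows that it is the ordinary integral whenever $f$ is integrable on $N$.

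Let $\sigma$ be unitarily induced from a discrete series. The form $\int_N^*\langle\sigma(u)e,e^\vee\rangle\psi_N(u)du$ is a Whittaker functional in each variable. So it vanishes unless $\sigma$ is some $\sigma_{it}$, and then it is a multiple of $J_{it}\otimes J^\vee_{it}$. Take $e$ and $e^\vee$ supported in $\overline QU_Q$, compactly modulo $\overline Q$. The integral then converges absolutely, and Fubini's theorem shows that the multiple is $1$. Consequently
$$\tW_{h,\sigma}(g)=\int_N^*h_\sigma(ug)\psi_N(u)du .$$

The functions $\mathbf N(\sigma)^Rh_\sigma$ are bounded in $\cC^w_0$. To see this, expand the trace along $\tK$-types. Each matrix coefficient is bounded by $\Xi$ times a power of the dimensions of the two types \cite{CHH}. The matrix entries of the operator attached to $h$ decrease rapidly in both types and in $\mathbf N(\sigma)$, because central elements of the enveloping algebras of $\tK$ and $\tG$ can be applied to $h$. Thus \eqref{HC} converges absolutely in $\cC^w_0$, and applying $\int^*$ gives the formula.

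Finally, $(X\tW_{h,\sigma})^\varphi(g)=\int_N^*f\psi_N$ with $f(y)=\int\varphi(x)(Xh_\sigma)(yxg)dx$. If $\varphi\in C_c^2(\tG)$, then by \eqref{xi} the two-sided derivatives of $f$ of order at most two are $\ll\mathbf N(\sigma)^{-R}\Xi(y)\Xi(g)$. Only these enter $\int^*$, so Lemma \ref{smoothing} gives the bound. \qed

\subsection{The Plancherel density}\label{density}

For almost every $t\in\R^b$, the trivial representation occurs exactly $b$ times in $\Sym^2\phi_{it}$. Put $\gamma^*(\Sym^2\phi_{it})=\lim_{s\to0}s^{-b}\gamma(s,\Sym^2\phi_{it})$.

\begin{prop}\label{prop density}
On a fundamental domain for the finite group that permutes the $t$ giving the same representation,
$$d\mu(\sigma_{it})=|2|^{-n}\,2^{-m}\,\left|\gamma^*(\Sym^2\phi_{it})\right|\frac{dt_1\cdots dt_b}{(2\pi)^b}.$$
\end{prop}

\pf By \cite{HC}, $d\mu$ is the Plancherel measure of the cover of $L$ divided by $j(\delta_{it})$. This is the scalar obtained by composing the two standard intertwining operators between $Q$ and $\overline Q$.

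The factor $\GL_{n_i}$ of $L$ contributes $\lim_{s\to0}|s^{-1}\gamma(s,\delta_i\otimes\delta_i^\vee)|\,dt_i/2\pi$ \cite[\S2]{HII}. The formal degree of $\delta_0$ is $|2|^{-m}2^{-m}|\gamma(0,\Sym^2\phi_0)|$ \cite[Appendix B]{ILM}.

To compute $j$, embed $\delta_\lambda$ in a principal series with characters $\chi_1\chi_\psi,\dots,\chi_n\chi_\psi$. Then $j^{-1}$ is a product of rank one factors over the roots of $U_Q$. Up to sign, a short root contributes $\gamma(0,\chi)\gamma(0,\chi^{-1})$ with $\chi=\chi_i\chi_j^{\pm1}$, as for $\mathrm{SL}_2$. We claim that a long root contributes, up to sign,
$$|2|^{-1}\gamma(0,\chi_i^2)\gamma(0,\chi_i^{-2}).$$
It suffices to check this for $\chi_i$ unitary and $\psi$ standard. For $F=\C$ it is the equality $|\gamma(0,\chi^2)|=2|\gamma(0,\chi)|$. For $F=\R$ and $\chi_i^2=|\cdot|^{2it}$, the intertwining operator acts on the vector of weight $\pm\half$ by a scalar of modulus $\sqrt{2\pi}\,|\Gamma(it)/\Gamma(\half+it)|$. So the factor is $t\tanh(\pi t)/2\pi$, while $|\gamma(0,|\cdot|^{2it})|^2=t\tanh(\pi t)/\pi$. This proves the claim.

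There are $n-m$ long roots in $U_Q$. The product of all the abelian $\gamma$-factors is the one that occurs for $\SO_{2n+1}$. By \cite{Sh}, its modulus is that of the $\gamma$-factor at $0$ of the complement of $\Sym^2\phi_0\oplus\bigoplus_i\delta_i\otimes\delta_i^\vee$ in $\Sym^2\phi_{it}$. Multiplying the contributions gives the proposition. \qed

\section{Zeta integrals and proof of the main theorems}\label{zeta}

\subsection{Notation}\label{notation}

Let $H=\Sp_{4n}(F)$. Let $N_H$, $K_H$ and $\delta_H$ be its upper unipotent subgroup, its standard maximal compact subgroup and the modular character of its Borel subgroup. Its Siegel parabolic is $P=\varrho(\GL_{2n})U$, where $\varrho(x)=\diag(x,w_{2n}{}^tx^{-1}w_{2n})$. We embed $G$ by $\iota(g)=\diag(1_n,g,1_n)$. Let $V$ be the unipotent radical of the standard parabolic subgroup with Levi factor $\GL_1^n\times G$. Set
$$w=\begin{pmatrix}&1_n&&\\&&&1_n\\-1_n&&&\\&&1_n&\end{pmatrix},\qquad V_w=V\cap w^{-1}N_Hw .$$

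Let $\pi$ be an irreducible generic representation of $\GL_{2n}(F)$. Let $I(\pi)$ be the space of smooth left $U$-invariant functions $W$ on $H$ such that, for every $g\in H$, the function $x\mapsto\delta_P(\varrho(x))^{-1/2}W(\varrho(x)g)$ lies in the Whittaker model of $\pi$. Put $W_s(u\varrho(x)k)=|\det x|^sW(u\varrho(x)k)$. The intertwining operator $M(s):I(\pi)\to I(\pi^\vee)$ is defined by
$$(M(s)W)_{-s}(g)=\int_UW_s\left(\varrho(\diag(1,-1,\dots,1,-1))\left(\begin{smallmatrix}&1_{2n}\\-1_{2n}&\end{smallmatrix}\right)ug\right)du .$$

Let $\omega=\omega_{\psi^{-1}}$ be the extended Weil representation of $V\rtimes\tG$ on $\mathcal S(F^n)$, as in \cite[\S2.4]{LM2}. Let $\xi_n=(0,\dots,0,1)$. Define
\begin{align*}
\cA_s(W,\Phi)(g)&=\int_{V_w\backslash V}W_s(wv\iota(g))\,\omega(vg)\Phi(\xi_n)\,dv,\\
Z(s,\tW,W,\Phi)&=\int_{N\backslash G}\tW(g)\,\cA_s(W,\Phi)(g)\,dg .
\end{align*}
The function $\cA_s(W,\Phi)$ is genuine and transforms on the left by $\psi_N$. Both expressions extend to the completed tensor product $I(\pi)\widehat\otimes\mathcal S(F^n)$ by the estimates below. We let $\mathcal D_\psi(\pi)$ be the image of this product under $(W,\Phi)\mapsto\cA_{-1/2}(M(\half)W,\Phi)$.

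The quotient $V_w\backslash V$ is represented by $w^{-1}Yw$, where $Y$ is the intersection of $wN_Hw^{-1}$ with the lower unipotent subgroup. Explicitly,
$$Y=\left\{y=\begin{pmatrix}1_{2n}&\\w_{2n}z&1_{2n}\end{pmatrix}\ \Big|\ z={}^tz,\ \ z_{ij}=0\text{ for }i,j\leqslant n\right\}.$$
Put $y'=(z_{n+1,1},\dots,z_{n+1,n})$. All we need to know about $\omega$ is that
\begin{equation}\label{weil}
|\omega(w^{-1}yw)\Phi(\xi)|=|\Phi(\xi\pm y')|,\qquad|\omega(a)\Phi(\xi)|=|\det a|^{1/2}|\Phi(\xi a)| .
\end{equation}

\subsection{Convergence of the Zeta integrals}\label{conv}

For a diagonal matrix $t\in\GL_{2n}(F)$, put $\|t\|=\prod_i\max(|t_i|,|t_i|^{-1})$ and $\Pi(t)=\prod_i\max(1,|t_i/t_{i+1}|)$. For $y\in Y$, write $y\in N_H\varrho(t(y))K_H$ with $t(y)$ diagonal.

\begin{lem}\label{geometry}
We have $|t_i(y)|\leqslant1$ for all $i$, and there is $C>0$ such that
$$|\det t(y)|^{-1}\ll\Pi(t(y))^{2n^2}(1+|y'|)^C .$$
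\end{lem}

\pf Write $t=t(y)$. The number $E_j=|t_1\cdots t_j|^{-1}$ is the norm of the exterior product of the last $j$ rows of $y$. It increases with $j$, which gives the first claim. Up to constants, $E_j$ is the largest absolute value of a minor formed from the first $j$ rows of $z$, the empty minor being $1$.

Replacing $y'$ by $0$ multiplies $y$ on the right by an element whose entries are $\ll1+|y'|$. This changes each $|t_i|$ by at most a power of $1+|y'|$. So we may assume that $y'=0$.

A nonzero minor from the first $n+1$ rows then has rows $I\subset[1,n+1]$ and columns $J\subset[n+1,2n]$. One from the first $n$ rows has rows $I'\subset[1,n]$ and columns $J'\subset[n+2,2n]$. The matrix $z$ is symmetric and vanishes on $I\times I'$. So its minor with rows $I\cup J'$ and columns $J\cup I'$ is, up to sign, the product of these two. Therefore $E_{2n}\gg E_{n+1}E_n$, that is,
$$|t_{n+2}\cdots t_{2n}|\ll|t_1\cdots t_n| .$$
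On the other hand $|t_i|\leqslant\Pi(t)|t_j|$ for $i\leqslant j$. Hence $|t_2\cdots t_n|\leqslant\Pi(t)^{n-1}|t_{n+2}\cdots t_{2n}|$. The two inequalities give $|t_1|^{-1}\ll\Pi(t)^{n-1}$, and so $|t_j|^{-1}\ll\Pi(t)^n$ for all $j$. \qed

Return to a family of Section \ref{families}. By induction in stages and \cite[Corollary 2.7.1]{BP1}, each $W\in I(\pi_{\lambda_0})$ belongs to a holomorphic section $\lambda\mapsto W_\lambda\in I(\pi_\lambda)$. Suppose that $|\Re(\lambda_i)|<\theta$ for all $i$. By \cite[Lemma 2.5.1, Proposition 2.6.1]{BP1} we have, for every $R\geqslant0$,
\begin{equation}\label{GLbound}
|W_{\lambda,s}(u\varrho(t)k)|\ll\delta_H(\varrho(t))^{1/2}|\det t|^{\Re(s)}\|t\|^\theta\,\Pi(t)^{-R},
\end{equation}
locally uniformly in $(s,\lambda)$. For $\Re(s)>\theta$, the operator $M(s)$ is a standard intertwining operator in its domain of absolute convergence. In that range $M(s)W_\lambda$ is holomorphic in $(s,\lambda)$ and satisfies \eqref{GLbound} too.

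\begin{lem}\label{estimate}
Let $\kappa\geqslant0$ satisfy $\Re(s)+\kappa>\theta$. The integral defining $\cA_s(W_\lambda,\Phi)$ converges absolutely, and for some $R$ we have
$$|\cA_s(W_\lambda,\Phi)(ak)|\ll\delta_B(a)^{1/2}|\det a|^{\Re(s)+1/2}\|a\|^{\theta+4n^2\kappa}(1+|a_n|)^R .$$
The bound is locally uniform in $(s,\lambda)$, and its constant is a continuous seminorm in $W_\lambda$ and in $\Phi$.
\end{lem}

\pf We have $w\iota(a)w^{-1}=\varrho(\underline a)$ with $\underline a=\diag(a_1,\dots,a_n,1_n)$. Substitute $\varrho(\underline a)y\varrho(\underline a)^{-1}$ for $y$. The Jacobian is $|\det a|^{-n}$. By \eqref{weil}, the integral of the absolute value becomes
$$|\det a|^{1/2-n}\int_Y\left|W_{\lambda,s}(\varrho(\underline a)\,y\,w\iota(k))\right|\,\left|\omega(k)\Phi(\xi_na\pm y')\right|dy .$$
Apply \eqref{GLbound} to $\underline a\,t(y)$ with the exponent $2n^2\kappa$. We have $\delta_H(\varrho(\underline a))^{1/2}|\det a|^{-n}=\delta_B(a)^{1/2}$ and $\Pi(t)\leqslant\|a\|^2\Pi(\underline at)$. Lemma \ref{geometry} therefore gives
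$$\|\underline a\,t(y)\|\leqslant\|a\|\,|\det t(y)|^{-1},\qquad\Pi(\underline a\,t(y))^{-2n^2\kappa}\ll\|a\|^{4n^2\kappa}|\det t(y)|^\kappa(1+|y'|)^{C\kappa}.$$
The last factor is absorbed by $\Phi$, at the cost of a power of $1+|a_n|$. What remains is
$$\int_Y\delta_H(\varrho(t(y)))^{1/2}|\det t(y)|^{\Re(s)+\kappa-\theta}dy .$$
This is a Gindikin--Karpelevich integral. It converges because its exponent is positive on the coroot of every root of $U$. \qed

\begin{cor}\label{cor conv}
Put $\eta=1/(20n^2)$.
\begin{enumerate}[(i)]
\item $\cA_s(W_\lambda,\Phi)(g)$ is entire in $(s,\lambda)$, and is locally bounded in $(s,\lambda,g)$.
\item Let $\pi$ be a tempered member of a family and let $\theta$ be small. For $\tW\in\cC_\theta$, the integral $Z(s,\tW,W,\Phi)$ converges absolutely for $\Re(s)>-\eta$.
\item Let $\theta<\half$ and $|\Re(\lambda_i)|<\theta$. For $\tW\in\cC_\theta$, the integral $Z(\half,\tW,W_\lambda,\Phi)$ converges absolutely.
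\end{enumerate}
In (ii) and (iii) the integral is continuous in $(\tW,W,\Phi)$, and the convergence is dominated, locally in $(s,\lambda)$, for $\tW$ in a bounded set.
\end{cor}

\pf For (i), take $\kappa$ large. By Lemma \ref{estimate} and the Iwasawa decomposition, the Zeta integral converges as soon as $\Re(s)+\half>2\theta+4n^2\kappa$. Take $\kappa=2\eta$ for (ii), and $\kappa=0$ for (iii). \qed

\subsection{The local functional equation and the main identity}\label{statement}

Let $\pi$ be irreducible and generic with trivial central character. Let $\sigma$ be irreducible, genuine and $\psi_N^{-1}$-generic, with parameter $\phi_\sigma$. Kaplan \cite{Ka} proved, over every local field of characteristic zero, that the $\gamma$-factor of these integrals is the Langlands--Shahidi factor, which for $F$ Archimedean is the Artin factor. In the present normalization (see \cite[\S3 and Appendix B]{ILM}) his result says that, for $\tW$ in the Whittaker model of $\sigma$,
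\begin{equation}\label{FE}
\begin{gathered}
Z(-s,\tW,M(s)W,\Phi)=\Gamma(s,\sigma)\,Z(s,\tW,W,\Phi),\\
\Gamma(s,\sigma)=|2|^{2ns}\frac{\gamma(s+\half,\phi_\sigma\otimes\pi)}{\gamma(s,\pi)\,\gamma(2s,\wedge^2\pi)} .
\end{gathered}
\end{equation}
We need this only for tempered data and $0<\Re(s)<\eta$. There both sides converge and are continuous in the vectors, so it does not matter whether these are taken smooth or finite under the maximal compact subgroups.

\begin{theo}\label{main}
Let $\lambda\in\cU$, $W\in I(\pi_\lambda)$, $\Phi\in\mathcal S(F^n)$, and let $h\in C_c^\infty(\tG)$ be genuine. Then
\begin{equation}\label{MI}
\int_Gh(g)\,\cA_{-1/2}(M(\half)W,\Phi)(g)\,dg=\epsilon(\half,\pi_\lambda,\psi)^{-1}\,Z(\half,\tW_{h,\sigma_\lambda},W,\Phi).
\end{equation}
\end{theo}

The proof occupies the next two sections. Let us first explain why it implies Theorem \ref{thm local}.

Write $\pi=\pi_\lambda$ and $\epsilon=\epsilon(\half,\pi,\psi)$. For $f\in I(\pi)\widehat\otimes\mathcal S(F^n)$, the linear form $e\mapsto Z(\half,\tW_e,f)$ is continuous on $\sigma_\lambda$, by Proposition \ref{family bound} and Corollary \ref{cor conv}(iii). It factors through the generic summand $\sigma$, and it depends equivariantly on $f$. By the Dixmier--Malliavin theorem \cite{DM}, applied to $f$, it is a smooth vector $e_f^\vee\in\sigma^\vee$.

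By \eqref{eh}, the right-hand side of \eqref{MI} is $\epsilon^{-1}\int_Gh\,\tW^\vee_{e_f^\vee}$. Since $h$ is arbitrary,
\begin{equation}\label{descent}
\cA_{-1/2}(M(\half)f)=\epsilon^{-1}\,\tW^\vee_{e_f^\vee}.
\end{equation}
The Zeta integral is not identically zero at $s=\half$ \cite[\S6]{GRS1}. So the $e_f^\vee$ form a nonzero subspace of $\sigma^\vee$ stable under the Schwartz algebra of $\tG$. By the Casselman--Wallach theorem \cite[Chapter 11]{W}, this subspace is $\sigma^\vee$. Thus $\mathcal D_\psi(\pi)$ is the Whittaker model of $\sigma^\vee$.

Replacing $\psi$ by $\psi^{-1}$ inverts $\chi_\psi$ and $\psi_N$. As $\phi_\lambda$ is self-dual, it exchanges $\sigma$ and $\sigma^\vee$. This proves (i).

Finally, set $[\tW_e,\tW^\vee_{e^\vee}]=\epsilon\,\langle e,e^\vee\rangle$. Then (ii) follows from \eqref{descent}, and (iii) from \eqref{reg}.

\subsection{Proof of Theorem \ref{main} for a dense set of tempered representations}\label{dense}

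Call $\pi=\pi_\lambda$ \emph{regular} if $\lambda\in i\R^b$ and $\phi_\lambda$ is multiplicity-free. The regular $\lambda$ are dense in $i\R^b$. In this section we fix a regular $\pi$ and write $\sigma_\pi=\sigma_\lambda$. We absorb $\lambda$ into the $\delta_i$, so that
$$\pi=\phi_0\oplus\bigoplus_{i=1}^b(\delta_i\oplus\delta_i^\vee).$$
The trivial representation occurs $m+b$ times in $\wedge^2\pi$ and $b$ times in $\Sym^2\pi$.

\begin{lem}\label{sign}
We have $\lim_{\eps\to0}\eps^b\gamma(1-\eps,\Sym^2\pi)=|\gamma^*(\Sym^2\pi)|^{-1}$.
\end{lem}

\pf The representation $\Sym^2\pi$ is self-dual with trivial determinant. So $\gamma(1-\eps,\Sym^2\pi)\gamma(\eps,\Sym^2\pi)=1$, and we must show that $\gamma^*(\Sym^2\pi)>0$. The $L$-factor is positive on $]0,\infty[$, so it is enough to see that the root number is $1$. It does not depend on $\psi$, which we take standard.

Let $\rho=\bigoplus_i\delta_i$, of dimension $d$. Then $\Sym^2\pi$ is the sum of four pieces.
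\begin{itemize}
\item $\Sym^2\rho$ together with its dual has root number $\det\rho(-1)^{d+1}$.
\item $\rho\otimes\rho^\vee$ has root number $\det\rho(-1)^{d-1}$.
\item $\rho\otimes\phi_0$ together with its dual has root number $\det\rho(-1)^{2m}=1$.
\item $\Sym^2\phi_0$ is a sum of representations $D_{2l}\oplus\mathrm{sgn}$ and $D_{l+l'}\oplus D_{l-l'}$ with $l>l'$ odd. Each has root number $i^{2l+2}=1$.
\end{itemize}
The product is $1$. \qed

\begin{prop}\label{limit}
Let $\Psi(\eps,\sigma)$ be a measurable function of $\eps\in[0,\frac14]$ and of the members $\sigma=\sigma_{it}$ of all the families. Suppose that $\Psi$ is continuous at $(0,\sigma_\pi)$, and that $|\Psi(\eps,\sigma)|\ll\mathbf N(\sigma)^{-R}$ for every $R$. Then
$$\lim_{\eps\to0^+}\int\Gamma(\half-\eps,\sigma)\Psi(\eps,\sigma)d\mu(\sigma)=\epsilon(\half,\pi,\psi)^{-1}\,\Psi(0,\sigma_\pi).$$
\end{prop}

\pf We first bound the integrand on the whole spectrum. Let $\rho$ be irreducible and bounded. By Stirling's formula, $\gamma(1-\eps,\rho)$ and $\gamma(0,\rho)$ are bounded by a power of the parameters of $\rho$, with one exception. For $\rho=|\cdot|^{ix}$ and $|x|\leqslant1$ we have instead
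$$|\gamma(1-\eps,\rho)|\ll|\eps-ix|^{-1},\qquad|\gamma(0,\rho)|\ll|x| .$$
If $\rho$ and $\rho'$ are irreducible, then $|\cdot|^{ix}$ occurs in $\rho'\otimes\rho^\vee$ if and only if $\rho'\simeq\rho|\cdot|^{ix}$, and then it occurs once.

Group the summands of $\pi$ into $m+b$ \emph{classes} $c$, namely the singletons $\{D_{l_j}\}$ and the pairs $\{\delta_i,\delta_i^\vee\}$. Fix $r_0\in\,]0,1[$ such that no two distinct summands of $\pi$ differ by a twist $|\cdot|^{ix}$ with $|x|\leqslant2r_0$.

Let $\sigma$ have parameter $\phi'_0\oplus\bigoplus_{j=1}^p(\rho_j\oplus\rho_j^\vee)$. Here $\phi_0'$ is the discrete part, and each $\rho_j$ varies with one coordinate $t_j$ of its family. Define:
\begin{itemize}
\item $e_c=1$ if $c$ is a singleton occurring in $\phi_0'$, and $e_c=0$ otherwise;
\item $d_{c,j}=|x|$ if $\rho_j\simeq\rho|\cdot|^{ix}$ for some $\rho\in c$ and $|x|<r_0$, and $d_{c,j}=r_0$ otherwise;
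\item $d_c=\min(r_0,d_{c,1},\dots,d_{c,p})$.
\end{itemize}
For each $j$, at most one class has $d_{c,j}<r_0$. Listing the characters $|\cdot|^{ix}$ with $|x|<r_0$ in $\phi_\sigma\otimes\pi$, we find
$$|\gamma(1-\eps,\phi_\sigma\otimes\pi)|\ll\mathbf N(\sigma)^C\prod_c\Big(\eps^{-e_c}\prod_j(\eps^2+d_{c,j}^2)^{-1}\Big).$$

Now look at $\Sym^2\phi_\sigma$. If $e_c=1$ and $d_{c,j}<r_0$, it contains $|\cdot|^{\pm id_{c,j}}$. If $d_{c,j}$ and $d_{c,j'}$ are both less than $r_0$, it contains two characters $|\cdot|^{\pm ix}$ with $|x|\leqslant d_{c,j}+d_{c,j'}$. By Proposition \ref{prop density}, the Plancherel density $d\mu/dt$ is therefore
$$\ll\mathbf N(\sigma)^C\prod_{e_c=1}\prod_jd_{c,j}^2\;\prod_{e_c=0}\prod_{j<j'}\max(d_{c,j},d_{c,j'})^2 .$$
When $e_c=1$, this cancels all the factors $(\eps^2+d_{c,j}^2)^{-1}$. When $e_c=0$, it cancels all but the one with the smallest $d_{c,j}$. Moreover $|\gamma(1-2\eps,\wedge^2\pi)|^{-1}\ll\eps^{m+b}$, which gives one factor $\eps$ for each class. Hence
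\begin{equation}\label{majorant}
|\Gamma(\half-\eps,\sigma)|\,\frac{d\mu}{dt}\ll\mathbf N(\sigma)^C\prod_{e_c=0}\frac{\eps}{\eps^2+d_c^2}.
\end{equation}

Each factor on the right is at most $\eps/r_0^2$ plus a finite sum of Poisson kernels in the variables $t_j$, truncated to intervals of length $2r_0$. Truncated kernels from different classes in the same variable have disjoint supports. So any product of these factors has integral $O(1)$ over a unit cube, uniformly in $\eps$ and in the family.

Fix $r\in\,]0,r_0[$. On the set where some class has $e_c=0$ and $d_c\geqslant r$, one factor in \eqref{majorant} is at most $\eps/r^2$. The number of families and of unit cubes on which $\mathbf N\leqslant T$ grows polynomially in $T$, while $\Psi$ decreases rapidly. This set therefore contributes $O(\eps/r^2)$.

On the complement, every class has $e_c=1$ or $d_c<r$. Each class then accounts for summands of $\phi_\sigma$ of at least the dimension that it has in $\pi$. A singleton with $e_c=0$ accounts for twice that dimension. Different classes account for different summands. Since $\dim\phi_\sigma=\dim\pi$, we must have
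$$\phi_\sigma=\phi_0\oplus\bigoplus_{i=1}^b\left(\delta_i|\cdot|^{it_i}\oplus\delta_i^\vee|\cdot|^{-it_i}\right),\qquad|t_i|<r .$$

It remains to compute the limit on this cube, on which $t\mapsto\sigma$ is injective. There,
$$\gamma(1-\eps,\phi_\sigma\otimes\pi)=g(\eps,t)\,\eps^{-m}\prod_i(\eps^2+t_i^2)^{-1}$$
with $g$ continuous. Setting $t=0$ and using $\pi\otimes\pi=\wedge^2\pi\oplus\Sym^2\pi$ and Lemma \ref{sign}, we get
$$g(0,0)=\beta\,|\gamma^*(\Sym^2\pi)|^{-1},\qquad\beta=\lim_{\eps\to0}\eps^{m+b}\gamma(1-\eps,\wedge^2\pi).$$
Also $\gamma(1-2\eps,\wedge^2\pi)^{-1}\sim(2\eps)^{m+b}\beta^{-1}$ and $\gamma(\half,\pi)=\epsilon(\half,\pi,\psi)$. Combining this with Proposition \ref{prop density},
$$\Gamma(\half-\eps,\sigma)\,d\mu(\sigma)=g_1(\eps,t)\prod_{i=1}^b\frac{\eps\,dt_i}{\pi(\eps^2+t_i^2)},$$
where $g_1$ is continuous and
$$g_1(0,0)=\frac{|2|^n\,2^{m+b}}{\epsilon(\half,\pi,\psi)\,|\gamma^*(\Sym^2\pi)|}\cdot\frac{|\gamma^*(\Sym^2\pi)|}{|2|^n\,2^m\,2^b}=\epsilon(\half,\pi,\psi)^{-1}.$$
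The Poisson kernels have mass one and concentrate at $t=0$. The proposition follows. \qed

We can now prove \eqref{MI} for the regular representation $\pi$. For $\Re(s)>0$ set
$$T(s)=\int_Gh(g)\,\cA_{-s}(M(s)W,\Phi)(g)\,dg .$$
This function is holomorphic by Corollary \ref{cor conv}(i), and $T(\half)$ is the left-hand side of \eqref{MI}.

Assume first that $0<\Re(s)<\eta$. Integrate over $N$ first, and insert the expansion of Proposition \ref{whittaker planch}. By that proposition and Corollary \ref{cor conv}(ii), the resulting integral over $N\backslash G$ and $\sigma$ converges absolutely. Using \eqref{FE}, we obtain
$$T(s)=\int Z(-s,\tW_{h,\sigma},M(s)W,\Phi)\,d\mu(\sigma)=\int\Gamma(s,\sigma)\,Z(s,\tW_{h,\sigma},W,\Phi)\,d\mu(\sigma).$$
In the strip $0<\Re(s)<\half$, the factor $\Gamma(s,\sigma)$ is holomorphic and grows polynomially in $\mathbf N(\sigma)$, locally uniformly in $s$. The last Zeta integral is holomorphic there and decreases rapidly in $\mathbf N(\sigma)$. So the equality of the two extreme terms holds in the whole strip.

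Put $\Psi(\eps,\sigma)=Z(\half-\eps,\tW_{h,\sigma},W,\Phi)$. It decreases rapidly by Proposition \ref{whittaker planch}. It is continuous at $(0,\sigma_\pi)$ by dominated convergence. Letting $s\to\half$, Proposition \ref{limit} gives \eqref{MI}. \qed

\subsection{Proof of Theorem \ref{main} in the general case}\label{general}

Let $\lambda_0\in\cU$ and $W\in I(\pi_{\lambda_0})$. Choose a holomorphic section $\lambda\mapsto W_\lambda$ through $W$, and keep $h$ and $\Phi$ fixed. We claim that both sides of \eqref{MI} are holomorphic functions of $\lambda\in\cU$. On a compact subset of $\cU$ we can choose $\theta<\half$ with $|\Re(\lambda_i)|<\theta$ for all $i$.

For the left-hand side, $M(\half)W_\lambda$ is holomorphic and satisfies \eqref{GLbound}, since $\half>\theta$. Corollary \ref{cor conv}(i) then applies.

For the right-hand side, $\epsilon(\half,\pi_\lambda,\psi)=\epsilon(\half,\phi_0,\psi)\prod_i\det\delta_i(-1)$ does not depend on $\lambda$. The functions $\tW_{h,\sigma_\lambda}$ are pointwise holomorphic in $\lambda$. By Proposition \ref{family bound} they stay in a bounded subset of $\cC_\theta$. So the Zeta integral is holomorphic, by Corollary \ref{cor conv}(iii).

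By Section \ref{dense}, the two sides agree at the regular points of $i\R^b$. These are dense, so the two sides agree on $i\R^b$. As $\cU$ is connected, they agree on $\cU$, and in particular at $\lambda_0$. This proves Theorem \ref{main}, and with it Theorem \ref{thm local}. \qed

\subsection{Proof of Theorem \ref{thm global}}\label{global}

Let $\pi$ and $\widetilde\pi$ be as in the introduction. We use two results of Lapid and Mao.
\begin{itemize}
\item By \cite[\S\S5--6, Theorem 6.2]{LM2}, at every place $v$ the two local descents of $\pi_v$ are irreducible, and the Zeta integral at $s=\half$ defines a pairing $[\cdot,\cdot]$ between them. Let $c_{\pi_v}$ be the constant such that the regularized integral of $[\sigma(u)\tW,\tW^\vee]\psi_N(u)$ equals $c_{\pi_v}\tW(1)\tW^\vee(1)$. Then the formula of Theorem \ref{thm global} holds with its right-hand side multiplied by $\prod_{v\in S}c_{\pi_v}^{-1}$.
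\item By \cite{LM3}, $c_{\pi_v}=\epsilon(\half,\pi_v,\psi_v)$ at every finite place.
\end{itemize}

Let $v$ be Archimedean. Each $\pi_i$ is the lift of a generic cuspidal representation of an odd orthogonal group \cite{GRS2}. This lift is compatible with Archimedean parameters \cite{CKPSS}, so the parameter of $\pi_v$ is symplectic. Since $\pi_v$ is unitary and generic, its exponents lie in $]-\half,\half[$. Theorem \ref{thm local} gives $c_{\pi_v}=\epsilon(\half,\pi_v,\psi_v)$.

For $S$ large we thus have $\prod_{v\in S}c_{\pi_v}=\epsilon(\half,\pi)$. Now $\pi$ is self-dual. Its completed $L$-function is finite and nonzero at $\half$, because $L^S(\half,\pi)\neq0$ and all local exponents lie in $]-\half,\half[$. The global functional equation therefore forces $\epsilon(\half,\pi)=1$. \qed

\end{document}
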